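\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\rd}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\indx}{index}
\DeclareMathOperator{\nul}{nullity}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

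\title{The Optimal Genus Term in the Comparison between \\
Area Index and Energy Index \\ of an Embedded Minimal Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement and discussion of results}

A closed minimal surface $\Sigma$ in a Riemannian manifold $M$ has an
index $i_A$ and a nullity $n_A$ with respect to area. Its conformal
parameterisation has an index $i_E$ with respect to energy. The main
theorem of Ejiri and Micallef \cite{EM} states that
\begin{equation}\label{em1}
i_E \leqslant i_A \leqslant i_E + r,
\end{equation}
where $r=6g-6$ for an immersion of genus $g\geqslant 2$. For closed
$M$ they also bounded $i_E$ by a multiple of the area, and obtained
(\cite{EM}, Theorem 4.3)
\begin{equation}\label{em2}
i_A+n_A \leqslant r + C(M)\Area(\Sigma).
\end{equation}
The term $r$ allows every direction in Teichm\"uller space to
contribute to the index. We show that, for embedded surfaces in a
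three-manifold, essentially half of this term can be removed.

\begin{thm}\label{main}
Let $M$ be a closed oriented Riemannian three-manifold and let
$\ep>0$. There is a constant $C(M,\ep)$ such that every closed,
connected, oriented, embedded minimal surface $\Sigma\subset M$ of
genus $g$ satisfies
\begin{equation}\label{main_ineq}
i_A+n_A \leqslant (3+\ep)\,g + C(M,\ep)\Area(\Sigma).
\end{equation}
\end{thm}

The remaining half is needed, even for the index alone.

\begin{thm}\label{sharp}
There are smooth metrics on $T^3$, arbitrarily close to a flat one,
with the following property. For every $g\geqslant 2$ there is a
closed, connected, oriented, embedded minimal surface of genus $g$ and
area less than $3$ with $i_A\geqslant 3g-3$. In particular,
$i_A-i_E\geqslant \frac12 r-C$ with $C$ independent of $g$.
\end{thm}

Thus, for embedded surfaces and up to multiples of the area, the
infimum of the admissible coefficients of $g$ in \eqref{em1} and
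\eqref{em2} is exactly $3$.

\begin{rems}\mbox{}
\begin{enumerate}[(1)]
\item There is no hypothesis on the curvature of $M$ or on the size of
the area. Inequality \eqref{main_ineq} is stronger than \eqref{em2},
and than the upper bound in \eqref{em1}, as soon as the genus is large
compared with the area.
\item The number $3g-3$ is familiar in nonpositive curvature. Toledo
\cite{T} proved that the energy is plurisubharmonic on Teichm\"uller
space when $M$ has nonpositive Hermitian sectional curvature, and this
leads to $i_A\leqslant 3g-3$; see Remark 1.1 in \cite{SS}. That
argument does not give the same bound for $i_A+n_A$. In a general
manifold, nearly null directions may become negative, and the main
difficulty is to count them.
\item The Lawson surface $\xi_{g,1}$ has index $2g+3$ \cite{KW}. The
surfaces in Theorem \ref{sharp} are elementary relatives of the
doublings introduced by Kapouleas and Yang \cite{KY}. See \cite{ChS}
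for doublings in generic metrics and \cite{KZ} for index computations.
\item Our constant $C(M,\ep)$ is not effective. We do not know whether
$\ep=0$ is allowed, or whether Theorem \ref{main} holds for immersed
surfaces or in higher codimension.
\end{enumerate}
\end{rems}

We next consider a complete oriented minimal surface $Y$ in $\R^3$ of
genus $g$ and total curvature $-4\pi d$. Its nullity is the dimension
of the space of bounded Jacobi fields. Theorem 3.2 of \cite{EM} bounds
$\indx(Y)+\nul(Y)$ by $4d+2g$, and Nayatani's estimate, quoted there,
bounds it by $3d+3g$ when $d\geqslant2$. Recently Chen, Huang and Xu
\cite{CHX} proved the sharp inequality
$\indx(Y)+\frac12(\nul(Y)-3)\leqslant 2d+g-1$, in which the nullity
has weight one half. One step in the proof of Theorem \ref{main} is a
bound in which it has full weight.

\begin{thm}\label{ftc}
A complete, connected, embedded minimal surface $Y\subset\R^3$ of
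finite total curvature $-4\pi d<0$ satisfies
$\indx(Y)+\nul(Y)\leqslant 3d+1$.
\end{thm}

Equality holds for the catenoid.

The paper is arranged as follows. In \S\ref{gauss} we show that a
surface whose genus is large compared with its area is a single sheet,
at the scale of its curvature, near most points. In \S\ref{limit} we
blow up at a random point, in the manner of Benjamini and Schramm
\cite{BS}. In \S\ref{spinors} we prove a vanishing theorem for
harmonic spinors and relate it to Jacobi fields. Theorems \ref{main}
and \ref{ftc} are proved in \S\ref{proofs}, and Theorem \ref{sharp} in
\S\ref{examples}.

\section{The Gauss metric and motivation for the proof of
Theorem \ref{main}}\label{gauss}

Scale $M$ so that its sectional curvatures lie in
$[-\frac12,\frac12]$, and fix a global oriented orthonormal frame
$e_1,e_2,e_3$. Let $\nu$ be the unit normal of $\Sigma$ and $S$ its
second fundamental form. We write $\|du\|^2$ for the Dirichlet
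integral.

Regard $\nu$ as a map into the unit tangent bundle $UM$ with the
Sasaki metric. By minimality, it induces $1+\frac12|S|^2$ times the
metric of $\Sigma$. We call this the \emph{Gauss metric}, mark its
quantities with hats, and write $\hmu$ for its area measure and
$V=\hmu(\Sigma)$. In an orthonormal frame $f_1,f_2$ of $\Sigma$, the
horizontal part of the tension field of $\nu$ is, up to sign,
$\sum R(\nu,\nabla_{f_a}\nu)f_a$. By the Codazzi equation, the
vertical part is, up to sign, the component of $\sum R(f_a,\nu)f_a$
orthogonal to $\nu$. So the mean curvature vector of
$\nu(\Sigma)\subset UM$ is the trace, over the tangent plane, of a
fixed smooth tensor on $UM$. In particular, it is bounded. If $\hat S$
is the second fundamental form of $\nu(\Sigma)$, the Gauss equation
and the Gauss--Bonnet theorem give
\begin{equation}\label{gb}
V=4\pi(g-1)+O(\Area(\Sigma)),\qquad \int|\hat S|^2\,d\hmu\leqslant CV.
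\end{equation}
Embed $UM$ isometrically in a Euclidean space. The Michael--Simon
inequality \cite{MS} and Nash's argument bound the heat kernel:
\begin{equation}\label{nash}
\hat p_t(x,y)\leqslant C/t\qquad(0<t\leqslant1).
\end{equation}
The same bound holds for the induced metric of $\Sigma$.

The second variation of area is
$Q(s)=\|ds\|^2-\int(|S|^2+\mathrm{Ric}(\nu,\nu))s^2\,dA$, so
\begin{equation}\label{Q}
\big|Q(s)-\|ds\|^2\big|\leqslant 2\int s^2\,d\hmu .
\end{equation}
Hence $i_A+n_A$ is at most the number of eigenvalues of $-\hat\Delta$
in $[0,2]$, which is at most $CV$ by \eqref{nash}. If Theorem
\ref{main} fails, there are therefore surfaces $\Sigma_n$ with
\begin{equation}\label{seq}
\Area(\Sigma_n)/g_n\to0,\qquad (i_A+n_A)(\Sigma_n)>(3+\ep)g_n .
\end{equation}
We fix such a sequence and pass to subsequences freely. Note that
$g_n\to\infty$ and $V_n/g_n\to4\pi$.

The following picture guides the proof. A small catenoidal neck adds
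one to the genus and a round sphere to the Gauss metric. That sphere
has four eigenvalues in $[0,2]$. One of them corresponds to
translation along the axis of the neck, and becomes slightly positive
for $Q$ because the neck is attached to the rest of the surface. In
general we shall prove that $-\hat\Delta$ has, asymptotically, at most
three eigenvalues per handle in $(0,2]$. We then show that each
eigenvalue tending to zero is compensated by a small positive
eigenvalue of $Q$.

Fix a small $r_0>0$. For $y\in M$ let $\rho(y)$ be the largest
$r\leqslant r_0$ such that $|S|\leqslant1/r$ on $\Sigma_n\cap B(y,r)$
and $\Area(\Sigma_n\cap B(y',r'))\leqslant\frac32\pi r'^2$ whenever
$d(y,y')+r'\leqslant r$. The function $\rho$ is $1$-Lipschitz. Put
\[
G_n(c)=\{x\in\Sigma_n : \rho(x)|S|(x)\geqslant c\}.
\]

\begin{prop}\label{good}
For every $\eta>0$ there is $c>0$ such that, for large $n$, some
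Lipschitz function $\chi\colon\Sigma_n\to[0,1]$ vanishes outside
$G_n(c)$ and satisfies
\[
\|d\chi\|^2+\int(1-\chi)\,d\hmu\leqslant\eta V_n .
\]
\end{prop}

The proof uses a second scale. The measure
$|\hat S|^2d\hmu+(V_n/\Area(\Sigma_n))\,dA$ has mass at most $CV_n$.
Let $\hat\rho(x)$ be the largest $r\leqslant r_0$ for which the
intrinsic Gauss ball $\hat B(x,r)$ has mass at most a small constant
$\ep_0$. This function is $1$-Lipschitz in the Gauss metric. The
blow-up argument of Choi and Schoen \cite{CS} applies to
$\nu(\Sigma_n)$, because its mean curvature is a fixed smooth function
of its tangent plane. It bounds $\hat S$ and all its derivatives on
$\hat B(x,\hat\rho(x)/2)$ in terms of $\hat\rho(x)$.

\begin{lem}\label{distortion}
Fix $r>0$. On $\{\hat\rho\geqslant r\}$ we have $|S|\to\infty$
uniformly, and $|\nabla S|\leqslant C_r|S|^2$ for large $n$.
\end{lem}

\begin{proof}
Let $\hat\rho(x_n)\geqslant r$. Along a subsequence, neighbourhoods of
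$x_n$ in $\hat B(x_n,r/2)$ have conformal parameterisations by the
unit disc whose lifts to $UM$ converge smoothly to an immersion. Write
the metric of $\Sigma_n$ as $e^{2u_n}|dz|^2$. Its area tends to zero
by the definition of $\hat\rho$, so the limit lies in a fibre of $UM$.
Hence $e^{u_n}\to0$, and $|S|e^{u_n}$ converges to a positive
function. This proves the first assertion and shows that $\Delta u_n$
is locally bounded. It is now enough to bound $\nabla u_n$ locally.
Indeed, $|S|$ is then comparable to $|S|(x_n)$ on an intrinsic disc of
radius comparable to $1/|S|(x_n)$, and interior estimates apply.

If there is no such bound, point selection gives $z_n$ in a compact
subset of the disc with $N_n=|\nabla u_n(z_n)|\to\infty$ and
$|\nabla u_n|\leqslant2N_n$ for $|z-z_n|\leqslant R_n/N_n$, where
$R_n\to\infty$. The functions $u_n(z_n+z/N_n)-u_n(z_n)$ subconverge to
an entire harmonic function with bounded gradient. After a rotation it
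is $\re z$. Rescale $M$ about the image of $z_n$ so that
$\ell_n=e^{u_n(z_n)}/N_n$ becomes the unit of length. The surfaces
converge to the map $w=e^z$ into a plane. Over compact parts of the
universal cover of $\C\setminus\{0\}$ they are thus graphs of
functions $v_n$, vanishing to first order at $w=1$.

The rescaled second fundamental form satisfies $N_n|S|\to a/|w|$ for
some $a>0$, and the ambient Christoffel symbols are
$O(\ell_n^2)=o(1/N_n)$. So $N_nv_n$ subconverges to a harmonic
function $v$ with $|\nabla^2v|=a/|w|$. Since $v_{ww}$ is holomorphic,
$v=\re(a'w\log w)$ plus an affine function, with $a'\ne0$. Consecutive
sheets of $v$ differ by $\re(2\pi ia'w)$, which changes sign. So
consecutive sheets of $v_n$ cross, contrary to embeddedness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
For small $r$, a maximal $2r$-separated subset of $\{\hat\rho<r\}$ has
at most $CV_n$ points. By the Fiala--Hartman inequality \cite{Ha}, the
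$r$-neighbourhood of $N$ points in a closed surface has area at most
$r^2(\pi N+\frac12\int K^-)$. With \eqref{gb}, this gives
$\hmu\{\hat\rho<r\}\leqslant Cr^2V_n$. Let $\chi_0$ be $0$ where
$\hat\rho\leqslant r^2$, $1$ where $\hat\rho\geqslant r$, and affine
in $\log\hat\rho$ in between. Summing over dyadic values of $\hat\rho$
gives
\begin{equation}\label{chi0}
\|d\chi_0\|^2+\hmu\{\chi_0\neq1\}\leqslant CV_n/\log(1/r).
\end{equation}

It remains to discard points which are close to another sheet. In the
rest of the proof we use the induced metric. By Lemma
\ref{distortion}, there is $b=b(r)>0$ such that, when
$\hat\rho(x)>r^2/2$, the component $D_x$ of
$\Sigma_n\cap B(x,b/|S|(x))$ through $x$ is a nearly flat disc on
which $|S|\leqslant2|S|(x)$. It divides the ball into two halves. Let
$h_\pm(x)\in(0,\infty]$ be the distances from $x$ to the parts of
$\Sigma_n\setminus D_x$ in these halves. Let $h$ be either function
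and put $\kappa=h|S|$. Where $\kappa<b/10$, the function $h$ is
locally the distance to a fixed closed set, so it is semiconcave.

We estimate $\nabla^2h$ by a two-point argument, in the spirit of
\cite{An} and \cite{Br}. Suppose that $h$ is twice differentiable at
$x$, that $\kappa$ is small, and that $y$ realises the distance. Let
$e$ be the unit tangent of the geodesic from $y$ to $x$, and identify
tangent spaces along it by parallel transport. Then
$T_y\Sigma_n=e^\perp$. Let $\nu$ point away from the half containing
$y$, and write $\ip{e}{\nu}=1-t$. We have
$0\leqslant t\leqslant1+C\kappa$ and $|\nabla h|^2=t(2-t)$. Let $f_a$
be principal directions at $x$, with curvatures $k_a$ with respect to
$\nu$. Let $\mathcal R$ be the rotation about $\nu\times e$ which
takes $\nu$ to $e$. Move $x$ and $y$ along geodesics of $\Sigma_n$
with velocities
\[
v_a=(1-\tfrac12hk_a)f_a,\qquad v_a'=(1-\tfrac12t)\mathcal Rf_a .
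\]
Add the second variation formulas for length for $a=1,2$. The boundary
terms at $y$ cancel by minimality, and those at $x$ add up to
$-(1-t)h|S|^2$. If $\pi$ is the projection onto $e^\perp$, then
$\sum|\pi f_a-v_a'|^2=t^2/2$. With $P=(I-\frac12hS)^2$ we obtain
\begin{align*}
h\tr(P\nabla^2h)
&\leqslant\sum|\pi v_a-v_a'|^2-(1-t)\kappa^2+Ch^2\\
&\leqslant\big(t/\sqrt2+\kappa/2\big)^2-(1-t)\kappa^2+Ch^2
\leqslant\tfrac34|\nabla h|^2-\tfrac34\kappa^2+Ch^2 ,
\end{align*}
provided $t\leqslant1.1$ and $\kappa\leqslant0.1$. Put $w=\log h$. We
have $P\geqslant(1-\kappa)I$ and, by Lemma \ref{distortion},
$|\dv P|\leqslant C_r\kappa(|\nabla w|+|S|)$. So for large $n$, on the
set where $\kappa$ is sufficiently small in terms of $r$,
\begin{equation}\label{super}
\dv(P\nabla w)\leqslant-\tfrac1{10}|\nabla w|^2-\tfrac14|S|^2 .
\end{equation}
By semiconcavity this holds in the sense of distributions.

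Let $L$ be large and $v=\log\kappa$. Let $\beta$ be $1$ where
$v\leqslant-2L$, $0$ where $v\geqslant-L$, and affine in $v$ in
between. By Lemma \ref{distortion},
$\ip{P\nabla w}{\nabla v}\geqslant\frac12|\nabla v|^2-C_r|S|^2$.
Testing \eqref{super} with $\chi_0^2\beta$ and using the
Cauchy--Schwarz inequality therefore gives
\[
\int\chi_0^2\beta|S|^2\,dA+L\int\chi_0^2|\nabla\beta|^2\,dA
\leqslant C\|d\chi_0\|^2+C_rV_n/L,
\]
with $C$ independent of $r$. Let $\beta_\pm$ correspond to $h_\pm$ and
put $\chi=\chi_0(1-\beta_+)(1-\beta_-)$. By \eqref{chi0}, it satisfies
the required estimate if we first take $r$ small and then $L$ large.
Where $\chi(x)>0$, the ball $B(x,e^{-2L}/|S|(x))$ meets $\Sigma_n$
only in $D_x$. So $x\in G_n(c)$ for some $c=c(r,L)$.
\end{proof}

\section{Blowing up at a random point}\label{limit}

Choose $x_n\in\Sigma_n$ with probability law $\hmu/V_n$. Take normal
coordinates at $x_n$ in the frame $e_1,e_2,e_3$, and rescale by
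$|S|(x_n)$. This factor tends to infinity in probability. The rescaled
distance to $\Sigma_n$ and the rescaled function $\rho$ are uniformly
Lipschitz and bounded at the origin. By the theorems of Prokhorov and
Skorokhod, we may assume that they converge locally uniformly on
$\R^3$, almost surely, and that $\nu(x_n)$ converges. We obtain a
random closed set $\Gamma\ni0$ and a random function $\rho$.

On $\{\rho>0\}$ the surfaces converge to $\Gamma$ smoothly and with
multiplicity one. Conversely, $\rho>0$ wherever they converge in this
way. Proposition \ref{good} shows that $\rho(0)>0$ almost surely. Let
$X$ be the component of $\Gamma\cap\{\rho>0\}$ through $0$. It is an
oriented minimal surface with $|S|(0)=1$. On $X'=\{y\in X:S(y)\ne0\}$
the Gauss metrics converge to the pull-back of the round metric by the
Gauss map. Let $\mu$ be the area measure of this metric, $\Delta$ its
Friedrichs Laplacian and $p_t$ its heat kernel.

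An object is called \emph{invariant} if it is a Borel function of
$(\Gamma,\rho)$ and the oriented component $X$ which commutes with
translations and dilations. In particular, it does not depend on the
base point. Every invariant function $T\geqslant0$ on $X\times X$
satisfies the \emph{mass transport principle} (cf.\ \cite{BS},
\cite{AL})
\begin{equation}\label{mtp}
\E\int_XT(0,y)\,d\mu(y)=\E\int_XT(y,0)\,d\mu(y).
\end{equation}
Indeed, $\hmu\otimes\hmu/V_n$ is symmetric, and the rescaled
coordinates at two nearby points with comparable $|S|$ differ in the
limit by a translation and a dilation. The symmetry passes to the
limit for bounded continuous functions of the data and of two points,
supported where $\rho$ and $|S|$ are bounded below at both points and
their distance is bounded. Such functions determine the limit measure,
and restriction to pairs in the same component gives \eqref{mtp}.

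\begin{lem}\label{heat}
Almost surely $X'$ is stochastically complete, that is,
$\int p_t(x,y)\,d\mu(y)=1$, and $\hat p_t\to p_t$ locally uniformly on
$X'\times X'$.
\end{lem}

\begin{proof}
Start the Brownian motion of the Gauss metric at the random point
$x_n$, and let $\tau$ be its exit time from $G_n(c)$. Then
$V_n\E e^{-\tau}$ is the capacity of $\Sigma_n\setminus G_n(c)$ for
the form $\|du\|^2+\int u^2d\hmu$. The test function $1-\chi$ of
Proposition \ref{good} shows that $\tau\leqslant t$ has probability at
most $e^t\eta$.

About each point of $G_n(c)$ there is a Gauss ball, with radius and
geometry controlled by $c$, which lies in $G_n(c/4)$ and on which
$|S|$ varies by at most a factor $2$. So, with probability at least
$1-2e^t\eta$, the path up to time $t$ is covered by a chain of at most
$N(c,t,\eta)$ such balls. On all these chains the rescaled $\rho$ and
$|S|$ are bounded below and the distance to $0$ is bounded. They
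therefore converge into a compact subset of $X'$. By Fatou's lemma,
Brownian motion on $X'$ explodes before time $t$ with probability at
most $2e^t\eta$. This proves the first assertion.

The Dirichlet heat kernels of a compact domain in $X'$ converge. They
differ from the full kernels by nonnegative solutions of the heat
equation whose integrals are the exit probabilities. These are small
for large domains, which proves the second assertion.
\end{proof}

By the Feynman--Kac formula, the same argument gives the convergence
of the heat kernels of $\hat\nabla^*\hat\nabla+q_n$ on Hermitian line
bundles. Here the potentials $q_n$ must be uniformly bounded, and the
bundles, connections and potentials must converge on compact subsets
of $X'$.

\begin{lem}\label{liouville}
The following hold almost surely.
\begin{enumerate}[(i)]
\item If $\phi\geqslant0$ is an invariant function and
$\mu(X)=\infty$, then $\int\phi\,d\mu$ is $0$ or $\infty$.
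\item $X$ is not contained in a half-space.
\end{enumerate}
\end{lem}

\begin{proof}
(i) On the event that the assertion fails, put
$T(x,y)=\phi(y)/\int\phi\,d\mu$. The left side of \eqref{mtp} is the
probability of this event, and the right side is $0$ or $\infty$.

(ii) On the event that the convex hull of $X$ is not $\R^3$, let $u$
be the distance to the complement of the hull. It is concave on the
hull, so it is superharmonic on $X$ and $\inf_Xu=0$. It is positive on
$X$ by the maximum principle. Apply \eqref{mtp} to
$p_1(x,y)u(y)/u(x)$. Conditionally on this event,
\[
\E\int p_1(0,y)\Big(\frac{u(y)}{u(0)}+\frac{u(0)}{u(y)}\Big)d\mu(y)
=2\,\E\int p_1(0,y)\frac{u(y)}{u(0)}\,d\mu(y)\leqslant2 .
\]
By Lemma \ref{heat}, this forces $u$ to be constant, a contradiction.
\end{proof}

We use two results of Meeks, P\'erez and Ros (\cite{MPR}, Theorem 1.1
and \S3).
\begin{enumerate}[(a)]
\item A minimal lamination of a ball punctured at $p$, on which
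$|S||y-p|$ is bounded, extends across $p$ as a minimal lamination.
\item The closure of a limit leaf of a minimal lamination of $\R^3$
minus at most one point is a plane.
\end{enumerate}

\begin{prop}\label{proper}
Almost surely $\overline X$ is a connected, nonflat, properly embedded
minimal surface in $\R^3$, and $\overline X\setminus X'$ is closed and
countable.
\end{prop}

\begin{proof}
We begin with a version of Lemma 2.3 of \cite{BS}. Embed $M$
isometrically in $\R^m$. For $x\in G_n(c)$ put $r=1/|S|(x)$. Call $x$
\emph{$(R,K)$-split} if there are $p_1,p_2\in B(x,Rr)$ with
$|p_1-p_2|\geqslant r/R$ and $\hmu(B(p_i,r/4R))\geqslant K$. We claim
that the split points have measure at most $C(c,R)V_n/K$.

Take a randomly translated dyadic grid in $\R^m$. Call a cube heavy if
its measure is at least $K/C_m$, where $C_m$ is a large constant. Call
it branching if it has at least two heavy children. The minimal heavy
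cubes are disjoint, so there are at most $C_mV_n/K$ branching cubes.
If $x$ is split, then $B(x,2Rr)$ contains two disjoint heavy cubes
with sides comparable to $r/R$. With probability at least $\frac12$,
this ball lies in one cube of side at most $CRr$. The smallest common
ancestor of the two heavy cubes is then a branching cube. Its side is
comparable to $r$ and its distance from $x$ is $O(r)$, with constants
depending on $R$. By the definition of $\rho$, the points of $G_n(c)$
related in this way to a given cube have measure at most $C(c,R)$.
This proves the claim.

Given $\eta>0$, we can thus choose $c$ and numbers $K(R)$,
$R=1,2,\dots$, such that for large $n$, with probability at least
$1-\eta$, the point $x_n$ lies in $G_n(c)$ and is not $(R,K(R))$-split
for any $R$. With probability at least $1-\eta$ this happens for
infinitely many $n$. Hence, almost surely, there is a subsequence
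along which the rescaled measures $\hmu$ converge to a locally finite
measure on $\R^3\setminus Z_0$, where $Z_0$ has at most one point.

By the curvature estimate of \cite{CS}, $|S|$ is locally bounded along
this subsequence outside a closed set $Z\supset Z_0$ such that
$Z\setminus Z_0$ is locally finite in $\R^3\setminus Z_0$. So
$\Gamma\setminus Z$ is a minimal lamination. A small punctured ball
about $p\in Z\setminus Z_0$ has small limit measure, so $|S||y-p|$ is
bounded near $p$. By (a), the lamination extends to
$\R^3\setminus Z_0$. By (b) and Lemma \ref{liouville}(ii), it has no
limit leaf. The leaf $Y$ containing $X$ is therefore properly embedded
in $\R^3\setminus Z_0$. The multiplicity of convergence is locally
constant on the connected set $Y\setminus Z$, and is one at the
origin. Hence $X=Y\setminus Z$.

Suppose that $\overline X$ is not smooth at the point $p$ of $Z_0$.
Then $p$ is invariant. Moreover $\mu(X)=\infty$, since otherwise
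\cite{CS} and (a) would remove the singularity. On $Y$ consider the
nonzero invariant measure
\[
m=\Delta_Y\log|y-p|\,dA=2\ip{y-p}{\nu}^2|y-p|^{-4}\,dA .
\]
It is finite on bounded sets, by the divergence theorem on annuli
about $p$: the inner boundary term has the favourable sign. Let
$R\in(0,\infty)$ be the least radius with
$m(B(p,R))\geqslant\frac12\min(1,m(Y))$. The invariant set
$X\cap\{R<|y-p|<2R\}$ has positive finite $\mu$-measure. This
contradicts Lemma \ref{liouville}(i).
\end{proof}

\section{Harmonic spinors and Jacobi fields}\label{spinors}

In this section $Y\subset\R^3$ is any connected, nonflat, properly
embedded minimal surface. Let $\zeta=(\nu_1+i\nu_2)/(1-\nu_3)$ be its
meromorphic Gauss map and put $\lambda=1+|\zeta|^2$. Its line element
is $\frac12\lambda|\phi|$, where $\phi$ is the holomorphic one-form in
the Weierstrass representation.

We remove from $Y$ a closed countable set which contains the poles and
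critical points of $\zeta$, and use $\zeta$ as a local coordinate. The
choice of this set is immaterial, because it has zero capacity and is
removable for square integrable holomorphic functions. Put
\[
\|f\|_j^2=\int_Y|f|^2\lambda^{-j}\,d^2\zeta,\qquad
\calB_j=\{f\text{ holomorphic}:\|f\|_j<\infty\}.
\]
Note that $d\mu=4\lambda^{-2}d^2\zeta$. The maps
$f\mapsto(-\zeta f,f)$ and $(f_1,f_2)\mapsto f_1+\zeta f_2$ are
bounded and give exact sequences
\begin{equation}\label{koszul}
0\to\calB_{j-1}\to\calB_j\oplus\calB_j\to\calB_{j+1}.
\end{equation}

The elements of $\calB_{-1}$ are square integrable harmonic spinors on
$Y$. To show that they vanish, we use the spinorial Reilly formula of
Hijazi, Montiel and Zhang \cite{HMZ} with the MIT bag boundary
condition \cite{HMR}.

\begin{lem}\label{vanish}
$\calB_{-1}=0$.
\end{lem}

\begin{proof}
Let $\Omega$ be the component of $\R^3\setminus Y$ with outward normal
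$\nu$. Let $\sigma_i$ be the Pauli matrices and
$\sigma(v)=\sum v_i\sigma_i$. On $\C^2$-valued functions put
\[
\calD=\sum_{i=1}^3\sigma_i\rd_i,\qquad
\calD_Y=\sum_{a=1}^2\sigma(f_a)\rd_{f_a},\qquad
P_\pm=\tfrac12(1\pm\sigma(\nu)).
\]
Since $Y$ is minimal, $\calD_Y$ is formally skew-adjoint and
anticommutes with $\sigma(\nu)$. Moreover,
$|\calD\Psi|^2-|\nabla\Psi|^2
=\sum_{i\ne j}\rd_i\ip{\Psi}{\sigma_i\sigma_j\rd_j\Psi}$.
So for $\Psi$ with compact support in $\overline\Omega$,
\begin{align}
2\re\int_\Omega\ip{\calD\Psi}{\Psi}
&=\int_Y\big(|P_+\Psi|^2-|P_-\Psi|^2\big),\label{green}\\
\int_\Omega|\nabla\Psi|^2&=\int_\Omega|\calD\Psi|^2
+2\re\int_Y\ip{\calD_YP_+\Psi}{P_-\Psi}.\label{reilly}
\end{align}

Let $f\in\calB_{-1}$ and put $\psi=(f\,d\zeta/\phi)P_+\xi$, where
$\xi=(0,1)$. Since $|P_+\xi|^2=1/\lambda$, we have
$\int_Y|\psi|^2dA=\frac14\|f\|_{-1}^2$. For any constant $\xi'$,
holomorphic multiples of $P_+\xi'$ are annihilated by $\calD_Y$. Near
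any point of $Y$, the spinor $\psi$ is a square integrable holomorphic
multiple of a nonvanishing $P_+\xi'$. So it is smooth on all of $Y$
and $\calD_Y\psi=0$. Let $\psi_R$ be $\psi$ times a standard cut-off
between the radii $R$ and $2R$. Then
$\|\calD_Y\psi_R\|_{L^2}\leqslant C/R$.

There is $\Psi_R\in L^2(\Omega)$, smooth on $\overline\Omega$, with
\[
\calD\Psi_R=R^{-1}\Psi_R\ \text{ in }\Omega,\qquad
P_+\Psi_R=\psi_R\ \text{ on }Y.
\]
Indeed, \eqref{green} gives
$\|(\calD+R^{-1})\Theta\|_{L^2}\geqslant R^{-1}\|\Theta\|_{L^2}$ for
compactly supported $\Theta$ with the adjoint boundary condition
$P_-\Theta=0$. After subtracting a compactly supported extension of
$\psi_R$, we obtain a weak solution from the Riesz representation
theorem. It is smooth up to the boundary because the boundary
condition is local and elliptic; see \cite{HMR} and \cite{BB}.

Apply \eqref{green} and \eqref{reilly} to $\Psi_R$ times cut-offs
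whose gradients tend uniformly to zero. The result is
\[
\frac2R\int_\Omega|\Psi_R|^2+\int_Y|P_-\Psi_R|^2=\int_Y|\psi_R|^2,
\qquad \int_\Omega|\nabla\Psi_R|^2\leqslant \frac CR .
\]
As $R\to\infty$, a subsequence converges in
$H^1_{\mathrm{loc}}(\overline\Omega)$ to a constant $\Psi$ which
belongs to $L^2(Y)$ and satisfies $P_+\Psi=\psi$. Since $Y$ has
infinite area, $\Psi=0$, and so $f=0$.
\end{proof}

Let $\calE\subset L^2(\mu)$ be the complex spectral subspace of
$-\Delta$ for the interval $[0,2]$, and let
$\calE'=\calE\cap\calB_2^\perp$. Orthogonality to $\calB_2$ is the
Fredholm condition of \cite{EM}, here imposed on complex functions.
The next lemma describes $\calE'$ by holomorphic data. For closed
surfaces, descriptions of Jacobi fields of this kind go back to
Montiel and Ros \cite{MR} and to Ejiri and Kotani \cite{EK}; see also
\cite{CHX}.

\begin{lem}\label{jacobi}
For $u\in\calE'$ put $\psi=u-\bar\zeta\lambda\db u$, and let $Ju$ be
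the orthogonal projection of $\bar\psi/\lambda$ onto $\calB_1$. Then
$J$ is a bounded antilinear map whose image is orthogonal to
$\calB_0+\zeta\calB_0$. Its kernel has dimension at most $3$, and is
zero if $\int\lambda^{-2}d\mu=\infty$.
\end{lem}

\begin{proof}
Write $\delta_jh=\lambda^j\rd(\lambda^{-j}h)$. By Weyl's lemma, the
orthogonal complement of $\calB_j$ for $\|\cdot\|_j$ is the closure of
$\delta_jC_c^\infty$. Since $\rd\db\log\lambda=\lambda^{-2}$,
H\"ormander's identity reads
\begin{equation}\label{horm}
\|\delta_jh\|_j^2=\|\db h\|_j^2+j\|h\|_{j+2}^2\qquad(h\in C_c^\infty).
\end{equation}

Let $u\in\calE'$, so that $\|\db u\|_0^2\leqslant2\|u\|_2^2$. Choose
$F_k\in C_c^\infty$ with $\|\delta_2F_k-u\|_2\to0$. By \eqref{horm},
$F_k\to F$ in $\|\cdot\|_4$ and $\db F_k\to\db F$ in $\|\cdot\|_2$,
where $u=\delta_2F$ and
\[
\|u\|_2^2=\|\db F\|_2^2+2\|F\|_4^2
=-\int\db u\,\bar F\lambda^{-2}\,d^2\zeta .
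\]
Consequently
\[
\|\db u+2\lambda^{-2}F\|_0^2+2\|\db F\|_2^2
=\|\db u\|_0^2-2\|u\|_2^2\leqslant0 .
\]
Thus $F=-\frac12\lambda^2\db u$ is holomorphic and
$\psi=u+2\bar\zeta F/\lambda=\rd F$. Also
$\|\bar\psi/\lambda\|_1=\|\psi\|_3\leqslant C\|u\|_2$, so $J$ is
bounded.

Choose $u_k\in C_c^\infty$ converging to $u$ in $H^1$ and put
$\psi_k=u_k+2\bar\zeta F_k/\lambda$. Then
\begin{equation}\label{psik}
\|\psi_k-\psi\|_3\to0,\qquad\|\db\psi_k\|_1\to0 .
\end{equation}
We have $\lambda^{-2}=\db(\bar\zeta/\lambda)$ and
$\zeta\lambda^{-2}=-\db(1/\lambda)$. For $f\in\calB_0$, integration by
parts and \eqref{psik} therefore give
\[
\int f\psi\lambda^{-2}\,d^2\zeta
=\int\zeta f\psi\lambda^{-2}\,d^2\zeta=0 .
\]
This is the asserted orthogonality.

Suppose that $Ju=0$. Choose $h_k\in C_c^\infty$ with
$\|\delta_1h_k-\bar\psi/\lambda\|_1\to0$ and put
$q_k=\bar h_k/\lambda$. Then $\|\db q_k-\psi\lambda^{-2}\|_{-1}\to0$,
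and $q_k$ converges in $\|\cdot\|_1$ by \eqref{horm}. The compactly
supported functions
\[
\alpha_k=\bar\zeta\psi_k/\lambda-q_k,\qquad
\beta_k=\psi_k/\lambda+\zeta q_k
\]
converge in $L^2(\mu)$. By \eqref{psik},
$\|\db\alpha_k\|_0+\|\db\beta_k\|_0\to0$, so their Dirichlet integrals
tend to zero. Their limits $\alpha,\beta$ are thus constants in
$L^2(\mu)$, and $\rd F=\psi=\alpha\zeta+\beta$. Hence $F$, which
determines $u$, is a polynomial in $\zeta$ of degree at most $2$. If
$\int\lambda^{-2}d\mu=\infty$, then $\mu(Y)=\infty$ and
$\alpha=\beta=0$. The constant $F$ then vanishes too, because
$\|F\|_4<\infty$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{ftc}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{ftc}]
The surface $Y$ is proper, and its Gauss map extends with degree $d$
to a closed surface of genus $g$. By \cite{FC} and \cite{MR},
$\indx(Y)+\nul(Y)=\dim\calE$. The space $\calB_j$ consists of the
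holomorphic sections of the canonical bundle tensored with
$\zeta^*\mathcal O(j)$. By the Riemann--Roch theorem,
\begin{equation}\label{rr}
\dim\calB_0=g,\qquad\dim\calB_j=jd+g-1\quad(j\geqslant1).
\end{equation}
Lemma \ref{vanish} and \eqref{koszul} show that
$\calB_0+\zeta\calB_0$ has dimension $2g$. Lemma \ref{jacobi} now
gives
\[
\dim\calE\leqslant(2d+g-1)+(d+g-1-2g)+3=3d+1.\qedhere
\]
\end{proof}

To make the same count on the random surface $X$, we use the von
Neumann dimension; cf.\ \cite{AL}, \S5. Let $H$ be an invariant closed
subspace of $L^2(X,\mu;\C^k)$ with reproducing kernel $K_H$, and put
\[
\Dim H=4\pi\,\E\,\tr K_H(0,0).
\]
This applies to spectral subspaces of $\Delta$ for bounded intervals
and, after multiplication by their weights, to the spaces $\calB_j$.
It is additive over orthogonal sums. If $T\colon H\to H'$ is
invariant, bounded, and linear or antilinear, then
\begin{equation}\label{rank}
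\Dim H=\Dim\ker T+\Dim\overline{TH}.
\end{equation}
To see this, apply \eqref{mtp} to $|U(x,y)|^2$, where $U$ is the
partial isometry in the polar decomposition of $T$.

Write $\Dim=\Dim_f+\Dim_\infty$, where the expectation is restricted
to the events $\mu(X)<\infty$ and $\mu(X)=\infty$ respectively. Each
term satisfies \eqref{rank}. Let $P_\infty$ be the probability of the
second event. On the first, write $\mu(X)=4\pi d$. Applying
\eqref{mtp} to $\tr K_H(x,x)/\mu(X)$ gives
\begin{equation}\label{finite}
\Dim_fH=\E\big[\dim H/d\,;\ \mu(X)<\infty\big].
\end{equation}
We put $\theta=\Dim\ker\Delta=\E[1/d\,;\ \mu(X)<\infty]$.

\begin{prop}\label{three}
$\Dim\calE\leqslant3+\theta$.
\end{prop}

\begin{proof}
By Proposition \ref{proper}, the results of \S\ref{spinors} apply to
$Y=\overline X$. Theorem \ref{ftc} and \eqref{finite} give
$\Dim_f\calE\leqslant3(1-P_\infty)+\theta$. We must show that
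$\Dim_\infty\calE\leqslant3P_\infty$.

We first claim that, with $C$ independent of $k\geqslant1$,
\begin{equation}\label{growth}
\Dim\calB_{2k}\leqslant2k+C .
\end{equation}
Let $D_n=\sqrt2\,\db$ act on the $k$-th power of the holomorphic
tangent bundle of $\Sigma_n$. We use the induced metric on the bundle
and the Gauss metric on the base. Then
\[
D_n^*D_n=\hat\nabla^*\hat\nabla+kq_n,\qquad
q_n=-K/(1+\tfrac12|S|^2),
\]
where $K$ is the Gauss curvature of $\Sigma_n$. Here
$|q_n|\leqslant1$, and $q_n\to1$ in probability. The Kato and
Golden--Thompson inequalities and \eqref{nash} give
$\tr e^{-D_n^*D_n}\leqslant C\int e^{-kq_n}d\hmu\leqslant(C+o(1))V_n$.
By the Riemann--Roch theorem,
\begin{equation}\label{trace}
\tr e^{-D_nD_n^*}\leqslant(2k+1)(g_n-1)+(C+o(1))V_n .
\end{equation}

Let $D$ be the closure of the limit operator on compactly supported
sections over $X'$. By the observation after Lemma \ref{heat}, the
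heat kernels of $D_n^*D_n$ converge to that of $D^*D$. For a smooth
form $\alpha$ with compact support in $X'$, the identity
\[
\ip{e^{-tD_nD_n^*}\alpha}{\alpha}=\|\alpha\|^2
-\int_0^t\ip{e^{-sD_n^*D_n}D_n^*\alpha}{D_n^*\alpha}\,ds
\]
shows that the heat kernels of $D_nD_n^*$ converge weakly to that of
$DD^*$. By parabolic regularity they converge locally uniformly. Now
$e^{-DD^*}$ dominates the projection onto $\ker D^*$. The map
$f\mapsto f\,d\zeta\otimes\phi^k$ and the Hodge star identify
$\calB_{2k}$ with this kernel. So \eqref{growth} follows from
\eqref{trace} and Fatou's lemma.

Put $m_j=\Dim_\infty\calB_j$. By \eqref{rr} and \eqref{finite},
$\Dim_f\calB_{2k}\geqslant(2k-1)(1-P_\infty)$. Hence
$m_{2k}\leqslant2kP_\infty+C$. Since $\calB_j\subset\calB_{j+1}$, all
the $m_j$ are finite. By \eqref{koszul} and \eqref{rank}, the
orthogonal complement of $\calB_j+\zeta\calB_j$ in $\calB_{j+1}$ has
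$\Dim_\infty$ equal to $m_{j+1}-2m_j+m_{j-1}$. In particular the
sequence $m_j$ is convex, and its growth bound forces
\[
m_{j+1}-m_j\leqslant P_\infty\quad\text{for all }j.
\]
Lemma \ref{vanish} gives $m_{-1}=0$. When $\mu(X)=\infty$, Lemma
\ref{liouville}(i) gives $\int\lambda^{-2}d\mu=\infty$, so the map $J$
of Lemma \ref{jacobi} is injective. Therefore
\[
\Dim_\infty\calE\leqslant m_2+(m_1-2m_0)
=(m_2-m_1)+2(m_1-m_0)\leqslant3P_\infty .\qedhere
\]
\end{proof}

Let $N_n(\Lambda)$ be the number of eigenvalues of $-\hat\Delta$ on
$\Sigma_n$ in $[0,\Lambda]$. Let $N(\Lambda)$ be the von Neumann
dimension of the corresponding spectral subspace on $X$. By Lemma
\ref{heat} and \eqref{nash},
$g_n^{-1}\tr e^{t\hat\Delta}\to4\pi\,\E\,p_t(0,0)$ for all $t>0$. The
continuity theorem for Laplace transforms gives
\begin{equation}\label{dos}
N_n(\Lambda)/g_n\to N(\Lambda)
\quad\text{at every point of continuity of }N.
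\end{equation}
The function $N$ is right continuous, $N(0)=\theta$ and
$N(2)\leqslant3+\theta$. It remains to remove the term $\theta$. In
what follows, $H^{\pm1}$ refers to the Gauss metric.

\begin{lem}\label{low}
Let $\eta>0$, and let $\omega_1,\omega_2,\omega_3$ be one-forms on
$\Sigma_n$ which are uniformly bounded in the Gauss metric. There are
spaces $\calU_n$ of real functions, of dimension at least
$(\theta-8\pi\eta-o(1))g_n$, such that, uniformly for $u\in\calU_n$,
\[
\|u\|_{L^2(dA)}+\|\hat\Delta u\|_{L^2(\hmu)}
+\sum_i\|\omega_i(\hat\nabla u)\|_{H^{-1}}\leqslant o(1)\|du\| .
\]
\end{lem}

\begin{proof}
By \eqref{dos} there are $\Lambda_n\to0$ with
$N_n(\Lambda_n)\geqslant(\theta-o(1))g_n$. On the span of the
eigenfunctions with eigenvalues in $(0,\Lambda_n]$ we have
$\|\hat\Delta^ju\|^2\leqslant\Lambda_n^{2j-1}\|du\|^2$ for
$j\geqslant1$. Let $\calU_n'$ be the subspace of functions which
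vanish on an independent Poisson process of intensity $\eta\hmu$. Put
\[
k_n(x)=\sup\{|\hat\nabla u(x)|^2:u\in\calU_n',\ \|du\|\leqslant1\}.
\]

We claim that $k_n(x_n)\to0$ in probability. We may assume that the
Poisson processes converge on compact subsets of $X'$. If
$k_n(x_n)\not\to0$, elliptic estimates give a limit $u$ of functions
$u_n-u_n(x_n)$ which is nonconstant and harmonic on $X'$. It has
finite Dirichlet integral, and it takes a single value $a$ on a
Poisson process of intensity $\eta\mu$. We show that almost surely
there is no such function.

If $X'$ is recurrent, every harmonic function with finite Dirichlet
integral is constant. Suppose that $X'$ is transient, and let $b_t$ be
an independent Brownian motion starting at $0$. By \eqref{mtp} and
Lemma \ref{heat}, the positive sequence $(\rho|S|)(b_j)$,
$j=0,1,\dots$, is stationary, so it does not tend to zero. By
transience, infinitely many of the $b_j$ are therefore centres of
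disjoint spherical discs in $X'$ of a common radius. Infinitely many
of the concentric discs of half that radius contain a Poisson point.
The Dirichlet integrals of $u$ over the discs tend to zero, so
$u(b_j)\to a$ along a subsequence. On the other hand, $u(b_t)$ is a
martingale bounded in $L^2$. Indeed, its expected quadratic variation
is $2\int G(0,y)|du|^2d\mu$, and the Green function $G$ is bounded
away from its pole. Hence $u(b_t)=a$ for all $t$, and $u$ is constant.
This proves the claim.

Fix realisations of the Poisson processes with at most $2\eta V_n$
points, such that $k_n=o(1)$ outside sets $E_n$ with
$\hmu(E_n)=o(V_n)$. Give $\calU_n'$ the Dirichlet norm, and consider
$T\colon\calU_n'\to H^{-1}$, $Tu=\omega_i(\hat\nabla u)$. Split $Tu$
into its restrictions to $\Sigma_n\setminus E_n$ and to $E_n$, and
split the second part at the spectral level $\Lambda\geqslant1$ of
$-\hat\Delta$. Using \eqref{nash} for the low frequencies, we bound
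the Hilbert--Schmidt norm by
\[
\|T\|_{HS}^2\leqslant C\int_{\Sigma_n\setminus E_n}k_n\,d\hmu
+C\Lambda\,\hmu(E_n)+C\dim\calU_n'/\Lambda .
\]
Since $\dim\calU_n'\leqslant CV_n$ and $\Lambda$ is arbitrary,
$\|T\|_{HS}^2=o(V_n)$. So $\|T\|=o(1)$ on a subspace of codimension
$o(V_n)$.

Finally, let $\Lambda=(V_n/\Area(\Sigma_n))^{1/2}\to\infty$. The
Laplacian of the induced metric has at most
$C\Lambda\Area(\Sigma_n)=o(V_n)$ eigenvalues below $\Lambda$.
Orthogonality to their eigenfunctions gives
$\|u\|_{L^2(dA)}^2\leqslant\|du\|^2/\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W=\sum u_ie_i$ be a vector field along $\Sigma_n$. Put
$s=\ip{W}{\nu}$, $\nu_i=\ip{e_i}{\nu}$ and $E(W)=\sum\|du_i\|^2$. The
Codazzi equation gives $\nabla^*\nabla\nu=|S|^2\nu+O(1)$. For any
function $\ph$, integration by parts therefore yields
\[
Q(s,\ph)=\int\big(\ip{\nabla W}{\nabla(\ph\nu)}
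-2\ph\ip{\nabla W}{\nabla\nu}+O(|W||\ph|)\big)\,dA .
\]
Since $\nabla W=\sum du_i\otimes e_i+O(|W|)$, this can be written as
\begin{equation}\label{bilinear}
Q(s,\ph)=\sum_i\int\big(-\nu_i\hat\Delta u_i
+\omega_i(\hat\nabla u_i)\big)\ph\,d\hmu
+O\big(\|W\|_{L^2(dA)}\|\ph\|_{H^1}\big).
\end{equation}
The one-forms $\omega_i$ depend only on $\Sigma_n$. They are
$O(1+|S|)$ in the induced metric, hence bounded in the Gauss metric.

Fix a small $\eta>0$ and take all $u_i$ in the space $\calU_n$ of
Lemma \ref{low}. Then \eqref{bilinear} gives
\begin{equation}\label{quasi}
\|Q(s,\cdot)\|_{H^{-1}}^2\leqslant o(1)E(W).
\end{equation}
Put $L=\sum du_i\otimes e_i$, and let $L^\top$ and $L^\perp$ be its
tangential and normal parts. The second variation formula for a vector
field which need not be normal gives
\[
Q(s)=Q_0(W)+o(1)E(W),\qquad
Q_0(W)=\int\big(|L^\perp|^2+2\det L^\top\big)\,dA .
\]
Clearly $Q_0\leqslant E$ and $\sum_iQ_0(ue_i)=\|du\|^2$. So on
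$\calU_n^3$ the eigenvalues of $Q_0$ with respect to $E$ are at most
$1$, and their sum is $\dim\calU_n$. At least $(1-6\eta)\dim\calU_n$
of them must exceed $2\eta$. For large $n$, we have
$Q(s)\geqslant\eta E(W)$ on the span of the corresponding
eigenvectors. In particular $W\mapsto s$ is injective there.

Let $\tau_k\geqslant-2$ be the eigenvalues of $Q$ with respect to
$L^2(\hmu)$, and let $s_k$ be the Fourier coefficients of $s$. By
\eqref{Q}, the form $Q+3\|\cdot\|^2_{L^2(\hmu)}$ is uniformly
equivalent to $\|\cdot\|^2_{H^1}$. So \eqref{quasi} shows that, for
large $n$ and nonzero $W$ in this span,
\[
\sum_k\Big(\frac\eta4\,\tau_k-\frac{\tau_k^2}{\tau_k+3}\Big)s_k^2>0 .
\]
The coefficient in brackets can be positive only if $0<\tau_k<\eta$.
Hence $Q$ has at least $(1-6\eta)\dim\calU_n$ eigenvalues in
$(0,\eta)$. By \eqref{Q},
\[
i_A+n_A+(1-6\eta)\dim\calU_n\leqslant N_n(2+\eta).
\]
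Divide by $g_n$, let $n\to\infty$ and then let $\eta\to0$. From
\eqref{dos} and Proposition \ref{three} we obtain
\[
\limsup_{n\to\infty}\frac{(i_A+n_A)(\Sigma_n)}{g_n}
\leqslant N(2)-\theta\leqslant3 .
\]
This contradicts \eqref{seq}.
\end{proof}

\section{Sharpness of the index estimate}\label{examples}

\begin{proof}[Proof of Theorem \ref{sharp}]
We first construct one neck with three negative directions. Use
cylindrical coordinates $(r,\vartheta,z)$ on $\R^3$. A surface is
minimal for $e^\Phi$ times the Euclidean metric exactly when its
Euclidean mean curvature $H$ equals $\rd_\nu\Phi$. For small $\tau>0$
put $\ell=\log(1/\tau)$ and $\Phi_0=-4z^2/\ell$. Consider the minimal
surface of revolution for $\Phi_0$ which is symmetric in $z$ and has a
waist of radius $\tau$. Its upper half is a graph $z=u(r)$ with
\[
f=\frac{ru'}{\sqrt{1+u'^2}},\qquad
f'=-\frac{8ru}{\ell\sqrt{1+u'^2}},\qquad f(\tau)=\tau,\quad u(\tau)=0 .
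\]
As long as $u\geqslant0$ and $r\leqslant3$, we have $f\leqslant\tau$.
So $u\leqslant\tau\operatorname{arccosh}(r/\tau)\leqslant2\tau\ell$,
and then $f\geqslant\tau(1-8r^2)$. It follows that $u$ increases for
$r\leqslant\frac14$, and that $u'=\tau/r+O(\tau r+\tau^3/r^3)$ for
$r\geqslant2\tau$. Hence $u=\tau\log(r/\tau)+O(\tau)$, and the
solution exists and is positive on $(\tau,3]$. As $\tau\to0$, the
equations give
\[
u/(\tau\ell)\to1,\qquad f/\tau\to1-4r^2
\]
smoothly on compact subsets of $(0,3]$. So $u'$ has a first zero
$r_1<1$.

Horizontal translations are isometries. They give Jacobi fields
$j\cos\vartheta$ and $j\sin\vartheta$, where the rotationally
symmetric function $j$ is positive for $r<r_1$ and vanishes at $r=r_1$
on both sheets. By strict domain monotonicity, the lowest Dirichlet
eigenvalue on $\{r<1\}$ is negative in each of these two Fourier
modes. In the rotationally symmetric mode it is smaller still. Thus
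the part $\{r<1\}$ of the surface has index at least $3$.

Next we make the surface and the metric flat for $r\geqslant2$. Let
$\beta(r)$ be a cut-off which is $1$ for $r\leqslant1$ and $0$ for
$r\geqslant2$. Put
\[
\tilde u=\tau\ell+\beta(u-\tau\ell),\qquad
\Phi=\beta\Phi_0+q(r)(z^2-\tilde u^2),\qquad
q=\frac{H-\rd_\nu(\beta\Phi_0)}{2\tilde u\sqrt{1+\tilde u'^2}},
\]
where $q$ is evaluated on the graph of $\tilde u$ and extended by
zero. The function $q$ is supported in $[1,2]$, and the surface
$z=\pm\tilde u$ is minimal for $\Phi$. Since
$\tilde u/(\tau\ell)\to1$ smoothly on $[1,2]$, we have $q\to0$
smoothly. Hence $\Phi\to0$ smoothly on compact sets. For
$r\geqslant2$, the function $\Phi$ vanishes and the surface consists
of two horizontal planes.

Let $T^3=\R^3/\mathbb Z^3$, and choose disjoint open intervals $I_g$,
$g\geqslant2$, in the last circle factor. Shrink the construction by
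the factor $1/(10g)$, and place $g-1$ disjoint copies of it side by
side at the middle height of $T^2\times I_g$. Multiply the sum of
their functions $\Phi$ by a cut-off in $z$ which is supported in $I_g$
and equals $1$ near the middle height. Call the result $\Phi_g$. By
choosing $\tau=\tau_g$ small enough, we may arrange that the surface
lies where this cut-off is $1$, and that $\sum_g\Phi_g$ converges in
$C^\infty$ to an arbitrarily small function.

In the resulting conformally flat metric, $T^2\times I_g$ contains an
embedded minimal surface consisting of two parallel tori joined by
$g-1$ necks. It has genus $g$ and area less than $3$. The negative
directions of different necks have disjoint supports, so
$i_A\geqslant3g-3$. Finally, $i_E$ is bounded independently of $g$ by
Theorem 4.3 of \cite{EM}.
\end{proof}

\end{document}
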